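# Existence and hydrodynamic limit of steady Boltzmann accretion onto a Schwarzschild black hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct stationary, spherically symmetric solutions of the hard-ball relativistic Boltzmann equation on a Schwarzschild background, for every temperature at infinity and all sufficiently small Knudsen numbers. The solutions are nonnegative, locally unique, and continuous across the event horizon. They converge, with a complete asymptotic expansion, to the transonic flow of Bondi and Michel. This derives the Bondi–Michel accretion rate from kinetic theory. The proof uses coercivity of the linearized collision operator in norms whose weights are exponential at moderate energies and polynomial at high energies, together with an energy estimate that remains valid through the sonic point.

**Contents.** 1. Introduction · 2. The nonlinear collision operator · 3. The linearized collision operator · 4. The reduced system · 5. Outline of the proof · 6. Energy and flux estimates · 7. Estimates at infinity · 8. Existence for the linearized problem

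## 1. Introduction

We consider a gas, at rest at infinity, falling steadily into the black hole
$$-(1-1/r)\,dt^2+2\,dt\,dr+r^2d\Omega^2 .$$
The horizon radius, the particle mass and the speed of light equal one, and the gravity of the gas is neglected. Fix $r_0\in(0,1)$. We seek stationary, spherically symmetric solutions of the Boltzmann equation
$$\varepsilon XF=Q(F,F),\qquad r\ge r_0,\tag{1.1}$$
where $X$ generates the geodesic flow and $\varepsilon>0$ is the Knudsen number.

In an orthonormal frame a particle has momentum $p\in\mathbb R^3$ and energy $E=E_p=\sqrt{1+|p|^2}$. For hard balls, that is, for a constant cross section,
$$Q(f,g)(p)=\int_{\mathbb R^3}\int_{S^2}B(p,q)\big(f(p')g(q')-f(p)g(q)\big)\frac{d\omega}{4\pi}\frac{dq}{E_q}.\tag{1.2}$$
Here $B=\sqrt{\gamma^2-1}$ with $\gamma=E_pE_q-p\cdot q$. The outgoing momenta $p',q'$ point along $\pm\omega$ in the center-of-momentum frame.

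Since $Q$ is Lorentz covariant, we may use the frame of any radially infalling observer. Given $u(r)>0$, set
$$W=\sqrt{1-1/r+u^2},\qquad e_0=\frac{\partial_t}{W+u}-u\,\partial_r,\qquad e_1=\frac{\partial_t}{W+u}+W\partial_r .$$
This frame is regular at the horizon. Write $p=(p_1,p_\perp)$. Spherical symmetry means that $F=F(r,p_1,|p_\perp|)$, and all solutions and sources below have this form. The radial velocity and the Killing energy of a particle are
$$v=Wp_1-uE,\qquad \mathcal E=WE-up_1 .$$
Conservation of $\mathcal E$ and $r|p_\perp|$ gives, with $'=d/dr$,
$$X=v\,\partial_r+\Big(\frac{W|p_\perp|^2}{r}-E(W'E-u'p_1)\Big)\partial_{p_1}-\frac vr\,p_\perp\cdot\partial_{p_\perp}.\tag{1.3}$$
This field preserves the measure $r^2dr\,dp/E$. Hence
$$\big(r^2\langle vf\rangle\big)'=r^2\langle Xf\rangle,\qquad\text{where }\ \langle f\rangle:=\int f\,\frac{dp}{E}.\tag{1.4}$$
At $r=r_0$ we have $W<u$, so $v<0$ for all $p$ and no boundary condition is needed.

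The collision invariants are $1,p,E$. The equilibria at rest in the frame are the Jüttner distributions $J=e^{\alpha-\beta E}$. In terms of the temperature $T=1/\beta$, the density $n$, and the enthalpy $h=K_3(\beta)/K_2(\beta)$, where the $K_j$ are modified Bessel functions,
$$\langle EJ\rangle=n,\quad \langle E^2J\rangle=n(h-T),\quad \langle p_1^2J\rangle=nT,\quad\langle Ep_1^2J\rangle=nTh .\tag{1.5}$$
The specific entropy is $\sigma=\beta h-\alpha$. The sound speed is given by $c_s^2=d\log h/d\log n$ at fixed $\sigma$.

Prescribe $n_\infty=1$ and $T_\infty>0$. As $\varepsilon\to0$, equation (1.1) formally reduces to the steady Euler equations, which integrate to
$$r^2nu=m,\qquad hW=h_\infty,\qquad\sigma=\sigma_\infty .\tag{1.6}$$
The *Bondi–Michel flow* [B, Mi] is the solution that passes from subsonic to supersonic at a radius $r_*>1$. Its sonic state and its flux are determined by
$$h^2=h_\infty^2(1+3c_s^2),\qquad r_*=\frac{1+3c_s^2}{4c_s^2},\qquad m=\tfrac12\,n\,r_*^{3/2}.\tag{1.7}$$
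It is a smooth function of
$$s:=1/r\in[0,1/r_0];$$
see Section 4.1. From now on $u$ and $W$ are those of this flow, and $J_0=e^{\alpha_0-\beta_0E}$ is its Jüttner distribution.

For parameters $\theta,N,k$, define
$$\delta=(\varepsilon/r)^N,\qquad \rho=J_0^{\theta}+\delta E^{-k},\qquad \|f\|_j=\operatorname*{ess\,sup}_{r,p}\frac{r^j|f|}{\rho}.$$

**Theorem 1.1.** *Let $T_\infty>0$, $r_0\in(0,1)$, $\theta\in(\frac12,1)$ and $N\ge2$, and let $k$ be sufficiently large. There are $\varepsilon_0,c_0>0$ such that, for $0<\varepsilon\le\varepsilon_0$, equation (1.1) has a continuous distributional solution $F^\varepsilon\ge0$ with the following properties.*

*(i) $\|F^\varepsilon-J_0\|_1\le C\varepsilon$. More generally, there are smooth functions $F_0=J_0,F_1,F_2,\dots$, independent of $\varepsilon$, such that for every $M\ge 0$*
$$\Big\|F^\varepsilon-\sum_{j=0}^M\varepsilon^jF_j\Big\|_1=O(\varepsilon^{M+1})\qquad\text{as }\varepsilon\to0 .$$

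*(ii) The rates of accretion of particles and of energy do not depend on $r$, and*
$$-4\pi r^2\langle vF^\varepsilon\rangle=4\pi m+O(\varepsilon),\qquad -4\pi r^2\langle v\mathcal EF^\varepsilon\rangle=4\pi mh_\infty+O(\varepsilon),$$
*with $m$ given by (1.7).*

*(iii) $F^\varepsilon$ is the only spherically symmetric solution of (1.1) satisfying $\|F-J_0-\varepsilon F_1\|_1\le c_0\varepsilon$.*

In particular, $F^\varepsilon$ tends to the prescribed equilibrium as $r\to\infty$. The accretion rate is not among the data: the equation determines it.

The two extreme regimes of this problem are well understood. For perfect fluids, transonic flows were constructed rigorously by Chaverra and Sarbach [CS] and by Chaverra, Mach and Sarbach [CMS]. For a collisionless gas, Rioseco and Sarbach [RS] found the steady state and proved its stability; see [GGDNS, MMS] for extensions. At low temperature the collisionless rate is far below the fluid rate. These kinetic results rely on integrating the geodesic flow, and they omit the collision term.

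With collisions, stationary relativistic solutions have been constructed in flat spacetime, for example on a half-line [WLJ] and in a slab [JY]. The relativistic Euler limit was justified by Speck and Strain [SS], following Caflisch [C], in flat spacetime and on bounded time intervals. Stationary hydrodynamic regimes of the classical equation include slab flows [ELM] and weak shocks [CN, MZ]. To our knowledge, Theorem 1.1 gives the first steady accretion solution of the collisional Boltzmann equation, and the first rigorous kinetic derivation of (1.7).

There are three difficulties.

- **High energies.** The quantity $X\log J_0$ grows like $E^2$, while the collision frequency grows like $E$. The weight $J_0^{-1}$ therefore fails. A global equilibrium $e^{-\beta\mathcal E}$ cannot replace it, because $\mathcal E$ does not control $E$ at the horizon. We add a very small polynomial tail to the Jüttner distribution and show that coercivity persists.
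- **The sonic point.** The linearized Euler system is singular at $r_*$. We use the sign with which its characteristic speed crosses zero.
- **Infinity.** The solution approaches equilibrium like $1/r$, which is critical for the quadratic term. We recover exactly this rate from the conserved fluxes.

Several tools are borrowed. We use the macro–micro decomposition of Liu and Yu [LY] in the stationary form of Métivier and Zumbrun [MZ]. There, an energy estimate controls the microscopic part, the integrated conservation laws control the fluid part, and a contraction argument concludes. Coercivity in norms for which the linearized operator is not symmetric, and the use of a finite-rank version of Kawashima's compensator [K], are also techniques of [MZ]. For polynomial weights, compare [C, GMM]. The passage from $L^2$ to $L^\infty$ follows the strategy of Guo [G]. The role of the sonic sphere as a horizon for sound goes back to Moncrief [Mo].

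We do not address dynamical stability, Knudsen numbers of order one, or rotating black holes.

## 2. The nonlinear collision operator

### 2.1. Gain and loss

Write $Q(f,g)=Q_+(f,g)-f\nu_g$, where $\nu_g=\int Bg\,dq/E_q$. The gain term $Q_+$ is symmetric in its arguments. Since $B\le\gamma+1\le2E_pE_q$,
$$|\nu_g|\le2E\int|g|\,dp.\tag{2.1}$$
The pre-post collisional change of variables gives
$$\langle\phi\, Q_+(f,g)\rangle=\iiint Bf(p)g(q)\phi(p')\frac{d\omega}{4\pi}\frac{dp\,dq}{E_pE_q}.\tag{2.2}$$
The outgoing energy is [S, §1]
$$E_{p'}=\frac{E_p+E_q}{2}+\frac12\sqrt{\frac{\gamma-1}{\gamma+1}}\;\omega\cdot(p+q).$$
Thus $E_{p'}$ and $E_{q'}$ are each uniformly distributed on an interval $I\subset[1,E_p+E_q]$. This interval contains $E_p$ and $E_q$, and
$$|I|\ge|E_p-E_q|,\qquad \frac B{|I|}=\frac{\gamma+1}{|p+q|}\le\frac{2E_pE_q}{|p+q|}.\tag{2.3}$$

### 2.2. Pointwise estimates for $Q_+$

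**Lemma 2.1.** *If $f,g\ge0$ are radial and continuous, then for $E\ge4$*
$$Q_+(f,g)\le E^{-2}\iint_{E_p+E_q\ge E}f(p)g(q)\,dp\,dq .$$

*Proof.* The function $Q_+(f,g)$ is radial. Taking $\phi=\phi(E)$ in (2.2) and using (2.3), we obtain
$$4\pi\sqrt{E^2-1}\;Q_+(f,g)\le\iint_{E_p+E_q\ge E}\frac{2f(p)g(q)}{|p+q|}\,dp\,dq .$$
The angular mean of $1/|p+q|$ is $1/\max(|p|,|q|)$. On the domain of integration this is at most $(E^2/4-1)^{-1/2}$. ∎

**Lemma 2.2.** *Fix $a_0>0$. Let $a_0\le a\le1/a_0$, $b\ge a+a_0$, $0\le\tau\le1$ and $k\ge6$, and set $\varphi=e^{-aE}+\tau E^{-k}$. Then*
$$Q_+(\varphi,\varphi)\le C_kE\varphi.\tag{2.4}$$
*Given $\eta>0$, if $k\ge k_0(\eta,a_0)$ and $\Lambda\ge\Lambda_0(\eta,a_0,k)$, then*
$$\mathbf 1_{E>\Lambda}\,Q_+(\varphi,e^{-bE})+Q_+(\mathbf 1_{E>\Lambda}\varphi,e^{-bE})\le\eta E\varphi.\tag{2.5}$$

*Proof.* We have $Q_+(E^{-k},E^{-k})\le C_kE^{1-k}$. For $E\ge4$ this follows from Lemma 2.1, since one incoming energy is at least $E/2$. For $E\le4$ it follows from $E_{p'}E_{q'}\ge E_q$. Moreover $Q_+(e^{-aE},e^{-aE})=e^{-aE}\nu_{e^{-aE}}$ and $e^{-aE}\le C_kE^{-k}$. This proves (2.4).

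By conservation of energy and (2.3),
$$e^{aE}Q_+(e^{-aE},e^{-bE})\le2E\int e^{-aE_q}\frac1{|I|}\int_Ie^{-a_0x}dx\,dq\le CE\int\frac{e^{-aE_q}\,dq}{1+|E-E_q|}\le C .$$
Next apply Lemma 2.1, splitting at $E_q=E/k$ and using $\int_{E_p\ge x}E_p^{-k}dp\le4\pi x^{3-k}/(k-3)$. For $E\ge4$ this gives
$$Q_+(E^{-k},e^{-bE})\le\frac Ck\,E^{1-k}+Ce^{-a_0E/k},$$
with $C$ independent of $k$. These two bounds control the first term of (2.5). They also control the second term on $\{E>\Lambda_1\}$, for a suitable $\Lambda_1$.

On $\{E\le\Lambda_1\}$, use $\mathbf 1_{E>\Lambda}\varphi\le C_k\Lambda^{-1}E^{1-k}$. The second term is then at most $C_k/\Lambda$, while $\varphi\ge e^{-a\Lambda_1}$. ∎

### 2.3. Weights and bilinear bounds

In the rest of this section and in Section 3, $J=e^{\alpha-\beta E}$ has parameters in a small fixed compact neighborhood of $(\alpha_0,\beta_0)(s)$. We choose this neighborhood so that $\theta\beta_0+a_0\le\beta\le2\theta\beta_0-a_0$ for some $a_0>0$. Set
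$$\mu=J+\delta^2E^{-k},\qquad|f|_\mu^2=\int\frac{f^2}{\mu}\,dp,\qquad|f|_\infty=\operatorname*{ess\,sup}_p\frac{|f|}{\rho}.$$
Since $\rho^2/\mu\le2J_0^{2\theta}/J+2E^{-k}$, we have, uniformly for $\delta\le1$,
$$|f|_\mu\le C|f|_\infty,\qquad\int E^j|f|\,dp\le C|f|_\mu\quad(2j+3<k).\tag{2.6}$$
Only finitely many $j$, independent of $k$, will be needed.

**Corollary 2.3.** *We have $|Q(f,g)/E|_\infty\le C|f|_\infty|g|_\infty$ and $|Q(f,g)/E|_\mu\le C|f|_\mu|g|_\mu$.*

*Proof.* For the loss term use (2.1) and (2.6). The first bound on the gain term is (2.4). For the second, the Cauchy–Schwarz inequality and (2.4) give
$$|Q_+(f,g)|^2\le Q_+(\mu,\mu)\,Q_+(f^2/\mu,g^2/\mu)\le CE\mu\,Q_+(f^2/\mu,g^2/\mu).$$
Divide by $E^2\mu$, integrate, and use (2.2) with $\phi=1$. ∎

## 3. The linearized collision operator

### 3.1. Symmetry and coercivity with the Jüttner weight

Let
$$Lf=Q(J,f)+Q(f,J)=-\nu f+Kf,\qquad\nu=\nu_J,\quad Kf=2Q_+(f,J)-J\nu_f .$$
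Define $\mathbb Pf\in J\operatorname{span}\{1,p,E\}$ by requiring that $f^\perp=f-\mathbb Pf$ satisfy $\langle(1,p,E)f^\perp\rangle=0$. The condition $\mathbb Pf=0$ does not depend on $J$, and $\mathbb P\big(Q(f,g)+Q(g,f)\big)=0$.

We use two classical facts; see [DE, GS, S].

**(a)** The operator $L$ is symmetric for the pairing $\langle fg/J\rangle$, and its kernel is the range of $\mathbb P$. For some $c_1>0$,
$$\nu\ge c_1E,\qquad-\langle fLf/J\rangle\ge c_1\int\frac{(f^\perp)^2}{J}\,dp.\tag{3.1}$$
This is usually stated with the orthogonal projection in $L^2(J^{-1}dp)$. The two versions are equivalent, since $\mathbb P$ is a bounded projection with the same range.

**(b)** The operator $f\mapsto2Q_+(f,J)$ has an integral kernel which is continuous in $(\alpha,\beta,p,p')$ for $p\ne p'$ and bounded by $C/|p-p'|$. Indeed, integrating out the conservation laws in bipolar coordinates gives the kernel
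$$\frac{1}{\pi E_{p'}|p-p'|}\int_{E_-(p,p')}^\infty\int_0^{2\pi}\big(\gamma(p',q')+1\big)J(q')\,d\phi\,dE_{q'},$$
where $E_-$ is the least admissible energy of $q'$.

The constant $c_1$ is uniform on our compact set of parameters. To see this, combine (b) with Lemma 3.1 below for $\delta=0$: the operator $J^{-1/2}E^{-1}LJ^{1/2}$ on $L^2(dp)$ is continuous in norm with respect to $(\alpha,\beta)$.

### 3.2. Coercivity with a polynomial tail

**Lemma 3.1.** *Given $\eta>0$, let $k$ and then $\Lambda$ be large. If $0\le\zeta(E)\le1$ and $\zeta=1$ for $E\le\Lambda$, then $E^{-1}(K-\zeta K\zeta)$ has norm at most $\eta$ for both $|\cdot|_\infty$ and $|\cdot|_\mu$, uniformly for $0\le\delta\le1$.*

*Proof.* Write $K-\zeta K\zeta=(1-\zeta)K+\zeta K(1-\zeta)$. The term $J\nu_f$ is handled by (2.1), since $\int_{E>\Lambda}\mu\,dp$ and $|\mathbf 1_{E>\Lambda}J|_\infty$ tend to zero as $\Lambda\to\infty$.

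For the gain term, the bound in $|\cdot|_\infty$ is (2.5). For $|\cdot|_\mu$, use
$$|Q_+(f,J)|^2\le Q_+(\mathbf 1_{\{f\neq0\}}\mu,J^{3/2})\;Q_+(f^2/\mu,J^{1/2}).$$
In each of the two pieces, (2.5) bounds the first factor by an arbitrarily small multiple of $E\mu$. By (2.2), $\langle Q_+(f^2/\mu,J^{1/2})\rangle\le C|f|_\mu^2$ with $C$ independent of $k$. ∎

We now fix $\eta=c_1/32$, then $k$, then $\Lambda$. From here on constants may depend on these choices, and $\varepsilon$ is small.

**Proposition 3.2.** *If $\mathbb Pf=0$, then $-\langle fLf/\mu\rangle\ge\frac{c_1}4|f|_\mu^2$.*

*Proof.* Let $f_0=\mathbf 1_{E\le\Lambda}f$ and $f_1=f-f_0$. By Lemma 3.1,
$$-\langle fLf/\mu\rangle\ge-\langle f_0Lf_0/\mu\rangle+c_1|f_1|_\mu^2-\eta|f|_\mu^2 .$$
On the support of $f_0$ we have $\mu/J=1+O_\Lambda(\delta^2)$. Hence (3.1) and $\mu\ge J$ give
$$-\langle f_0Lf_0/\mu\rangle\ge\tfrac{c_1}2|f_0|_\mu^2-c_1|\mathbb Pf_0|_\mu^2-C_\Lambda\delta^2|f|_\mu^2 .$$
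Finally, $|\mathbb Pf_0|_\mu=|\mathbb Pf_1|_\mu\le C\big(\int_{E>\Lambda}\mu\,dp\big)^{1/2}|f|_\mu$. Increase $\Lambda$ if necessary, and then take $\varepsilon$ small. ∎

**Lemma 3.3.** *We can write $K=K_s+K_c$, where*
$$|K_sf/E|_\infty\le2\eta|f|_\infty,\qquad K_cf(p)=\big\langle v\,\kappa(s,\alpha,\beta,p,\cdot)\,f\big\rangle,$$
*and $\kappa$ is smooth, independent of $\varepsilon$, and compactly supported in both momenta.*

*Proof.* Take $\zeta$ smooth and compactly supported in Lemma 3.1. On its support, $\rho$ is bounded above and below. By (b), the kernel of $\zeta K\zeta$ is a continuous function of $(\alpha,\beta,p)$ with values in $L^1(dp')$.

In a fixed ball, the set $\{|v|<\tau\}$ has measure $O(\tau)$, uniformly in $s$, because $\partial_{p_1}(v/E)\ge W/E^3$. We can therefore approximate the kernel, uniformly in $L^1(dp')$, by smooth kernels vanishing near $v(s,p')=0$. Divide such a kernel by $v/E$. Averaging over rotations about the $p_1$-axis ensures that $K_c$ respects the symmetry. ∎

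### 3.3. Inversion

Call a function of $p$ and of parameters in a compact set *tame* if it is smooth and each of its derivatives is bounded by a power of $E$.

**Lemma 3.4.** *Let $(\alpha,\beta)$ depend smoothly on the parameters. If $\chi_1,\chi_2$ are tame, so is $Q(J\chi_1,J\chi_2)/J$. If $\chi$ is tame and $\mathbb P(J\chi)=0$, there is a unique tame $\phi$ with $L(J\phi)=J\chi$ and $\mathbb P(J\phi)=0$.*

*Proof.* Since $J(p')J(q')=J(p)J(q)$, the quotient $Q(J\chi_1,J\chi_2)/J$ is a Lorentz covariant trilinear expression in $(J,\chi_1,\chi_2)$, in which $J$ appears only as $J(q)$. The boost generators $E\partial_{p_i}$ act on it by the Leibniz rule. This proves the first claim.

Let $L^\infty_j=E^jL^\infty$ with $j\ge2$. By (2.3),
$$\frac1{|I|}\int_Ix^jdx\le(E+E_q)^j\min\Big\{1,\frac{E+E_q}{(j+1)|E-E_q|}\Big\}.$$
By dominated convergence, $|\phi|\le E^j$ implies
$$\frac{|K(J\phi)|}{\nu J}\le\Big(\frac2{j+1}+o(1)\Big)E^j\qquad(E\to\infty).$$
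The restriction of this operator to bounded output energies is compact, by (b) and the Arzelà–Ascoli theorem. So $\phi\mapsto K(J\phi)/(\nu J)$ is a strict contraction plus a compact operator on $L_j^\infty$.

It follows that $J^{-1}(L+\mathbb P)J:L^\infty_j\to L^\infty_{j+1}$ is Fredholm of index zero. It is injective by (a), hence invertible. This gives $\phi$.

For a Lorentz transformation $\mathsf L$ near the identity, $\phi\circ\mathsf L$ solves the same problem with data $J\circ\mathsf L$ and $\chi\circ\mathsf L$. The operator depends smoothly on $\mathsf L$ and the parameters. For each $l$, the source is $C^l$ with values in $L^\infty_{j+1}$ once $j$ is large. Hence $\phi\circ\mathsf L$ is $C^l$ with values in $L_j^\infty$, and $\phi$ is tame. ∎

## 4. The reduced system

### 4.1. The Bondi–Michel flow

**Proposition 4.1.** *With $m$ as in (1.7), system (1.6) has a solution on $0<r<\infty$ which is smooth in $s\ge0$ and has $n=1$ at $s=0$. The function $c_s^2W^2-u^2$ vanishes only at $r_*$, where its $r$-derivative is positive.*

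The level-set argument below is that of [CS, CMS]. We include it, with the thermodynamic inequalities it requires.

*Proof.* **Thermodynamics.** Let $H=\beta h$, $c_p=dh/dT$ and $c_v=c_p-1$, and let a dot denote $\beta\,d/d\beta$. The Bessel recurrences give $H>4$ and
$$c_p=\beta^2+5H-H^2,\qquad\dot H=H-c_p,$$
$$\dot c_p=2\beta^2-(2H-5)\dot H=(2c_p-5)H-3c_p .$$
From $h=1+\frac5{2\beta}+\frac{15}{8\beta^2}+O(\beta^{-3})$ we get $c_p\to5/2$ as $\beta\to\infty$. Since $\dot c_p<0$ wherever $0<c_p\le5/2$, it follows that $c_p>5/2$ everywhere.

At a zero of $\dot c_p$ we have $\dot H>0$, so $\ddot c_p=(2c_p-5)\dot H>0$. If $\dot c_p\ge0$ at some point, $c_p$ would increase from there on, contradicting its limit. Thus $-3c_p<\dot c_p<0$.

On an isentrope, $d\log n=-c_v\,d\log\beta$ and $c_s^2=c_p/(c_vH)<5/12$. The quantity $\xi=d\log c_s/d\log n$ satisfies
$$2\xi+c_s^2=\frac{\dot c_p}{c_pc_v^2}+\frac1{c_v}\in\Big(-\frac23,\frac23\Big).$$
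Consequently,
$$\xi<\tfrac13,\qquad1-c_s^2+\xi>0.\tag{4.1}$$

**Level sets.** On the isentrope $\sigma=\sigma_\infty$, system (1.6) reads
$$\Psi(s,n):=n^2s^{-4}\big(s-1+h_\infty^2/h^2\big)=m^2 .$$
We have $\partial_n\Psi=2ns^{-4}(s-S(n))$, where $S=1-(1-c_s^2)h_\infty^2/h^2$. By (4.1), $dS/dn>0$, and $S$ increases from $1-h_\infty^2<0$ to $1$.

For $0<s<1$, therefore, $\Psi(s,\cdot)$ increases from $0$ to a nondegenerate maximum $\hat\Psi(s)$ at $\hat n=S^{-1}(s)$, and then decreases to $-\infty$. For $s\ge1$ it increases from $0$ to $\infty$. Moreover,
$$\frac{d\hat\Psi}{ds}=\hat n^2s^{-5}\Big(1-(1+3c_s^2)\frac{h_\infty^2}{h^2}\Big)\Big|_{n=\hat n}.$$
By (4.1) the bracket has positive derivative. It is negative at $s=0$ and tends to $1$ as $s\to1$. Hence $\hat\Psi$ has a unique, nondegenerate minimum at some $s_*=1/r_*$. Setting $m^2=\hat\Psi(s_*)$ gives (1.7).

Choose the root of $\Psi=m^2$ with $S(n)>s$ for $s<s_*$, and the root with $S(n)<s$ for $s>s_*$. These roots are simple. Near $s_*$ the equation has the form $a(s,n)^2(n-\hat n)^2=b(s)^2(s-s_*)^2$, with $a,b>0$ smooth. Our branch is $a(n-\hat n)=-b(s-s_*)$, so it is smooth and crosses $\hat n$ transversally. Since $c_s^2W^2-u^2=S(n)-s$, the sign assertion follows.

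At $s=0$, apply the implicit function theorem to $1-h_\infty^2/h^2=s-m^2s^4/n^2$ near $n=1$. This gives the chosen root, because $S(1)>0$. ∎

In particular, $u=s^2\hat u$ with $\hat u=m/n>0$ smooth in $s$. From (1.3),
$$XE=u|p_\perp|^2/r-p_1(W'E-u'p_1)=O(r^{-2}E^2).\tag{4.2}$$

### 4.2. The flux matrix

Let $J=e^{\alpha-\beta E}$ with $\alpha,\beta$ smooth in $s$. Put
$$\psi=(1,\mathcal E,\log J),\qquad\Phi[f]=r^2\langle v\psi f\rangle\in\mathbb R^3 .$$
The vector $\psi$ is obtained from $(1,E,s^2p_1)$ by a matrix that is smooth and invertible up to $s=0$. For symmetric $f$ we can thus write $\mathbb Pf=J\,z\cdot\psi$ with $z\in\mathbb R^3$. Let $z^\flat(s)$ be the smooth vector with $z^\flat\cdot\psi=s^2p_1$.

By (1.4) and (1.5),
$$\Phi[J]=-r^2nu\,(1,hW,1-\sigma),\qquad\Phi[J]'=r^2\langle\psi XJ\rangle+\big(0,0,r^2\langle XJ\rangle\big).\tag{4.3}$$
For the rest of this section take $J=J_0$. Then (1.6) and (4.3) give $\mathbb PXJ_0=0$. Define
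$$A=r^2\langle v\,\psi\otimes\psi\,J_0\rangle,\qquad A_\infty=A|_{s=0},\qquad z_\infty=z^\flat(0),\qquad d=A_\infty z_\infty .$$

**Lemma 4.2.** *The symmetric matrix $A$ is smooth in $s\in[0,1/r_0]$, and it has the following properties.*

*(i) It is invertible except at $r_*$, where its kernel is a line $\mathbb R\ell$ and $\ell\cdot A'\ell>0$. If $b(s)$ is smooth and $\ell\cdot b(s_*)=0$, then $A^{-1}b$ is smooth.*

*(ii) $\ell\cdot d\ne0$.*

*(iii) For all $z,w\in\mathbb R^3$,*
$$c|z|^2\le r^2\,z\cdot A'z+C|Az|^2,\tag{4.4}$$
$$c|w|^2\le-w\cdot A_\infty^{-1}w+C(z_\infty\cdot w)^2+C(\ell\cdot w)^2.\tag{4.5}$$

*Proof.* In the basis $(1,E,s^2p_1)$, the quadratic form $A$ has matrix
$$\begin{pmatrix}-\hat u\,\Gamma&W\varpi\\W\varpi^T&-u^2nTh/\hat u\end{pmatrix},\qquad\Gamma=\int(1,E)\otimes(1,E)\,J_0\,dp,\quad\varpi=nT\binom1h .$$
Under the probability $J_0\,dp/n$, the variable $E$ has mean $h-T$ and variance $c_vT^2$. Therefore
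$$\varpi\cdot\Gamma^{-1}\varpi=nT^2(1+1/c_v)=nThc_s^2 .$$
So $A$ is smoothly congruent to
$$\operatorname{diag}\Big(-\hat u\,\Gamma,\ \frac{nTh}{\hat u}\,(c_s^2W^2-u^2)\Big).$$
With Proposition 4.1 this proves (i). It also shows that $A_\infty$ has signature $(-,-,+)$.

By (1.5) and (1.6), $\langle p_1^2\psi J_0\rangle=nT(1,h_\infty,-\sigma_\infty)$. This vector equals $d$ at $s=0$, so it is a positive multiple of $d$ for every $s$. Up to normalization,
$$\ell\cdot\psi=\frac W{\hat u}(\Gamma^{-1}\varpi)\cdot(1,E)+s_*^2\,p_1 .$$
Hence $\langle p_1^2(\ell\cdot\psi)J_0\rangle=(W/\hat u)\,\varpi\cdot\Gamma^{-1}\varpi>0$, which proves (ii).

Inequality (4.4) follows from (i) by compactness, since $r^2A'=-\partial_sA$.

For (4.5), it suffices to show that $-w\cdot A_\infty^{-1}w>0$ when $w\neq0$ and $z_\infty\cdot w=\ell\cdot w=0$. The vector $z_\infty$ is null for $A_\infty$, because $z_\infty\cdot\psi=0$ at $s=0$. Write $w=A_\infty z$. Then $z$ is $A_\infty$-orthogonal to $z_\infty$. By the signature, $z\cdot A_\infty z\le0$, with equality only if $z\in\mathbb Rz_\infty$. In that case $w\in\mathbb Rd$, and (ii) forces $w=0$. ∎

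### 4.3. Hilbert approximation

Let $\mathscr S$ be the space of symmetric functions $J_0\chi$ with $\chi(s,p)$ tame. By (1.3) and (4.2), $XJ_0\in s^2\mathscr S$ and $X(s\mathscr S)\subset s^2\mathscr S$.

**Proposition 4.3.** *Let $F_0=J_0$. For $j\ge1$ there are constants $a_j,b_j$ and functions $F_j\in s(a_j-b_jE)J_0+s^2\mathscr S$ such that*
$$XF_{j-1}=\sum_{i=0}^jQ(F_i,F_{j-i}),\qquad\mathbb PXF_j=0 .$$

*Proof.* Suppose $F_0,\dots,F_{j-1}$ are known. By Lemma 3.4, the first equation determines $F_j^\perp\in s^2\mathscr S$. Write $F_j=F_j^\perp+J_0\,z\cdot\psi$.

The components of $J_0X\psi$ are $0,0,XJ_0$, so $\langle(\mathbb PF_j)X\psi\rangle=0$. By (1.4), the condition $\mathbb PXF_j=0$ is then equivalent to $\Phi[F_j]'=r^2\langle F_j^\perp X\psi\rangle$. This says that $Az=w+b(s)$, where $w$ is constant and
$$b(s)=-s^{-2}\langle v\psi F_j^\perp\rangle-\int_0^sx^{-4}\langle F_j^\perp X\psi\rangle(x)\,dx .$$
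The function $b$ is smooth up to $s=0$.

Take $w=\lambda d-b(0)$. By Lemma 4.2(ii) we can choose $\lambda$ so that $\ell\cdot(w+b(s_*))=0$. Then $z$ is smooth and $z(0)=\lambda z_\infty$, so $z\cdot\psi$ vanishes at $s=0$. Its $p_1$-coefficient is $O(s^2)$. Thus $F_j$ has the stated form. ∎

## 5. Outline of the proof

### 5.1. The perturbation equation

Fix $M\ge5$ and set
$$F_a=\sum_{j=0}^M\varepsilon^jF_j,\qquad\mathcal R=\varepsilon XF_a-Q(F_a,F_a).$$
By Proposition 4.3,
$$\mathbb P\mathcal R=0,\qquad\|\mathcal R/E\|_2\le C\varepsilon^{M+1}.\tag{5.1}$$

The difference $F_a-J_0$ decays only like $1/r$. We absorb its leading part into the equilibrium by taking, from now on,
$$J=J_0\exp\Big(s\sum_{j=1}^M\varepsilon^j(a_j-b_jE)\Big),\qquad\text{so that}\quad\|F_a-J\|_2\le C\varepsilon .$$
The objects $L,\mathbb P,\mu,\psi,\Phi,z^\flat,h$ now refer to this $J$. The matrix $A$ is still that of $J_0$. Since $J=J_0$ at $s=0$, we still have $z^\flat(0)=z_\infty$.

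Put $\mathcal Bf=Q(F_a-J,f)+Q(f,F_a-J)$. By Corollary 2.3,
$$\mathbb P\mathcal B=0,\qquad|\mathcal Bf/E|\le C\varepsilon r^{-2}|f|\quad\text{in both }|\cdot|_\mu\text{ and }|\cdot|_\infty.\tag{5.2}$$
The function $F=F_a+f$ solves (1.1) if and only if
$$\mathcal Lf:=\varepsilon Xf-Lf-\mathcal Bf=Q(f,f)-\mathcal R.\tag{5.3}$$

**Proposition 5.1.** *Let $\varepsilon$ be small, $\mathbb Pg=0$ and $\|g/E\|_2<\infty$. Then $\mathcal Lf=g$ has a unique solution on $r\ge r_0$ with $\|f\|_1<\infty$. It satisfies*
$$\|f\|_1\le C\varepsilon^{-5/2}\|g/E\|_2,\tag{5.4}$$
$$\int_{r_0}^\infty|f|_\mu^2\,dr\le C\varepsilon^{-2}\int_{r_0}^\infty r^2|g/E|_\mu^2\,dr.\tag{5.5}$$

Sections 6–8 prove this proposition. We first deduce the theorem from it.

### 5.2. Bounds on the transport operator

By (4.2),
$$|X\mu|\le C\big(r^{-2}E^2J+r^{-1}\delta^2E^{1-k}\big).\tag{5.6}$$
Also $EJ\le C(1+|\log\delta|)\mu$, because $EJ\le\delta^2E^{-k}$ once $E\ge C(1+|\log\delta|)$. The same argument applies to $\rho$. Hence
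$$|X\mu|\le C|\log\varepsilon|\,E\mu,\qquad|X(\rho/r)|\le C|\log\varepsilon|\,E\rho/r.\tag{5.7}$$
Thus the polynomial tail allows the collision frequency to dominate the transport of the weights.

Let $R\le\infty$ and $c_1E/2\le\tilde\nu\le CE$. Consider $\varepsilon Xf+\tilde\nu f=g$ on $[r_0,R)$. When $R<\infty$, impose
$$f(R,p)=0\quad\text{for }v<0.\tag{5.8}$$
The field $X/E$ grows at most linearly in $p$ and has bounded radial component. Its backward trajectories $x(-t)$ never leave through $r=r_0$. They therefore exist until the time $t_R(x)\le\infty$ at which they reach $R$. For bounded $g/E$, the unique bounded solution is
$$\mathcal Tg(x)=\frac1\varepsilon\int_0^{t_R(x)}\exp\Big(-\frac1\varepsilon\int_0^t\frac{\tilde\nu}E(x(-t'))\,dt'\Big)\frac gE(x(-t))\,dt .$$
The operator $\mathcal T$ preserves positivity. When $R=\infty$ and $\tilde\nu$ is continuous, it also preserves continuity.

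By (5.7), $(\varepsilon X+\tilde\nu)(\rho/r)\ge\frac{c_1}4E\rho/r$. By comparison,
$$\|\mathcal Tg\|_1\le C_0\|g/E\|_1,\qquad C_0=4/c_1.\tag{5.9}$$
Note that $C_0\eta=1/8$. Unless stated otherwise, $\tilde\nu=\nu$. Lemma 3.3 and (5.2) then give
$$\|\mathcal T(K_s+\mathcal B)f\|_1\le\tfrac12\|f\|_1.\tag{5.10}$$
Finally, applying (1.4) to $\kappa f$, we find
$$|\partial_rK_cf|_\infty\le C\big(|f|_\infty+|Xf/E|_\infty\big).\tag{5.11}$$

### 5.3. Proof of Theorem 1.1

**Existence.** By (5.1), (5.4) and Corollary 2.3, the map
$$f\mapsto\mathcal L^{-1}\big(Q(f,f)-\mathcal R\big)$$
preserves a ball $\|f\|_1\le C\varepsilon^{M-3/2}$. Its Lipschitz constant there is $O(\varepsilon^{M-4})$. Its fixed point gives a solution $F=F_a+f$ of (1.1). Define $F^\varepsilon$ to be this solution for $M=5$.

**Uniqueness and expansion.** Let $\tilde F$ be a solution as in (iii), and let $f=\tilde F-F^\varepsilon$. Then
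$$\mathcal Lf=Q(\phi,f)+Q(f,\phi),\qquad\phi=\tfrac12(\tilde F+F^\varepsilon)-F_a,$$
and $\|\phi\|_1\le c_0\varepsilon+C\varepsilon^2$. By (5.5) and Corollary 2.3,
$$\int|f|_\mu^2\,dr\le C(c_0+\varepsilon)^2\int|f|_\mu^2\,dr<\infty .$$
So $f=0$ if $c_0$ and $\varepsilon$ are small. This proves (iii).

In particular, for each $M\ge5$ the solution constructed above equals $F^\varepsilon$ when $\varepsilon$ is small. Since $M$ is arbitrary, (i) follows. The two fluxes in (ii) are constant by (1.4). Evaluating them at $r=1$, using (i) and (4.3), proves (ii).

**Continuity.** Let $f=F^\varepsilon-F_a$. By (5.11), the function $\phi=K_cf-\mathcal R$ is continuous, and $\|\phi/E\|_1=O(\varepsilon^{7/2})$. With $\phi$ held fixed, $f$ is a fixed point of
$$\tilde f\mapsto\mathcal T\big((K_s+\mathcal B)\tilde f+Q(\tilde f,\tilde f)+\phi\big).$$
By (5.10), this map is a contraction of the ball $\|\tilde f\|_1\le\varepsilon$. It preserves continuity, by dominated convergence. Hence $f$ is continuous.

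**Nonnegativity.** Write $F=F^\varepsilon=F^+-F^-$. By (i), for small $\varepsilon$,
$$\|F^-\|_1<\infty,\qquad F^-=0\ \text{ for }E\le\Lambda,\qquad F^+\le J_0+C\varepsilon\rho,\qquad\nu_F\ge c_1E/2 .$$
With $\tilde\nu=\nu_F$ we have
$$F=\mathcal TQ_+(F,F)\ge-2\,\mathcal TQ_+(F^-,F^+).$$
By Lemma 2.2, $\|Q_+(F^-,F^+)/E\|_1\le(\eta+C\varepsilon)\|F^-\|_1$. Thus (5.9) gives $\|F^-\|_1\le(\frac14+C\varepsilon)\|F^-\|_1$, and $F^-=0$. ∎

## 6. Energy and flux estimates

In Sections 6 and 7, $f$ solves $\mathcal Lf=g$ on $[r_0,R]$, with $\mathbb Pg=0$ and $\|f\|_1+\|g/E\|_2<\infty$. Constants do not depend on $\varepsilon$ or $R$.

Since $|Xf|\le C_{\varepsilon,f,g}E\rho$, the function $f$ is absolutely continuous along almost every characteristic and has traces where $v\ne0$. Identity (1.4) therefore applies to $f^2/\mu$ and to the moments used below. Indeed, by (4.2), a cutoff at large $E$ produces errors that vanish by dominated convergence.

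Write
$$f=J\,z\cdot\psi+f^\perp,\qquad\Phi=\Phi[f],\qquad\mathcal H=r^2\langle vf^2/\mu\rangle,\qquad y_1=\langle vp_1f\rangle=z^\flat\cdot\Phi .$$
With all integrals over $[r_0,R]$, set
$$Z^2=\int\frac{|z|^2}{r^2}\,dr,\qquad D^2=\int r^2|f^\perp|_\mu^2\,dr,\qquad G^2=\int r^2|g/E|_\mu^2\,dr,$$
and $Y^2=Z^2+D^2/\varepsilon$.

### 6.1. The differential inequalities

**Lemma 6.1.** *For small $\varepsilon$,*
$$|\Phi'|+r^{-2}|\Phi-Az|\le C\big(|f^\perp|_\mu+\varepsilon r^{-2}|z|\big),\tag{6.1}$$
$$\mathcal H'+z\cdot A'z+\frac c\varepsilon\,r^2|f^\perp|_\mu^2\le\frac C\varepsilon\,r^2|g/E|_\mu^2+C\varepsilon r^{-2}|z|^2.\tag{6.2}$$

*Proof.* The parameters of $J$ and $J_0$ differ by $O(\varepsilon)$ in $C^1$, as functions of $s$. Hence (4.3) gives $r^2\langle\psi XJ\rangle=O(\varepsilon r^{-2})$. Likewise, $r^2\langle v\psi\otimes\psi J\rangle=A+O(\varepsilon)$ in $C^1$. Differentiating this by (1.4), we obtain
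$$r^2\langle\psi\otimes\psi\,XJ\rangle=A'+O(\varepsilon r^{-2}).\tag{6.3}$$

Since $\mathbb PXf=0$, we have $\Phi'=(0,0,r^2\langle fX\log J\rangle)$. The fluid part of $f$ contributes $r^2z\cdot\langle\psi XJ\rangle$ to the last component, and $|X\log J|\le Cr^{-2}E^2$. With (2.6), these observations prove (6.1).

Put $\tilde g=g+\mathcal Bf$. Then $\mathbb P\tilde g=0$, and by (5.2),
$$|\tilde g/E|_\mu\le|g/E|_\mu+C\varepsilon r^{-2}\big(|z|+|f^\perp|_\mu\big).$$
By (1.4),
$$\mathcal H'=\frac{2r^2}\varepsilon\big\langle(Lf^\perp+\tilde g)f/\mu\big\rangle-r^2\big\langle f^2X\mu/\mu^2\big\rangle.\tag{6.4}$$

*The first term of (6.4).* We have $\mathbb Pf/\mu=z\cdot\psi\,(1-\delta^2E^{-k}/\mu)$, and $z\cdot\psi$ is a collision invariant. Since $|\delta^2E^{1-k}|_\mu\le C\delta$,
$$\big|\langle(Lf^\perp+\tilde g)\,\mathbb Pf/\mu\rangle\big|\le C\delta|z|\big(|f^\perp|_\mu+|\tilde g/E|_\mu\big).$$
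Now $\delta\le C\varepsilon r^{-2}$. By Proposition 3.2 and Young's inequality, the first term of (6.4) is at most
$$-\frac c\varepsilon\,r^2|f^\perp|_\mu^2+\frac C\varepsilon\,r^2|g/E|_\mu^2+C\varepsilon r^{-2}|z|^2 .$$

*The second term of (6.4).* Expand $f^2=(\mathbb Pf+f^\perp)^2$.

- The part quadratic in $f^\perp$ is $O(|\log\varepsilon|\,r^2|f^\perp|_\mu^2)$, by (5.7).
- The mixed part is at most $Cr^2|z|\,|X\mu|_\mu|f^\perp|_\mu\le C|z|\,|f^\perp|_\mu$, by (5.6).
- For the fluid part, note that $|(J/\mu)^2X\mu-XJ|\le Cr^{-1}\delta^2E^{2-k}$. By (6.3), this part equals $-z\cdot A'z+O(\varepsilon r^{-2}|z|^2)$.

One more use of Young's inequality gives (6.2). ∎

### 6.2. Determination of the fluxes

By (6.1), $\Phi$ is nearly constant. One of its three components is controlled at the sonic point, and the other two at the outer boundary.

**Proposition 6.2.** *For $\varepsilon$ small and $R$ large,*
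$$Y^2+\sup|\Phi|^2+|\mathcal H(R)|\le C\Sigma,\qquad\Sigma:=\frac{G^2}\varepsilon+\max\{-\mathcal H(R),0\}+|y_1(R)|^2 .$$

*Proof.* Let $w=\Phi(R)$. By (6.1) and the Cauchy–Schwarz inequality,
$$\sup|\Phi-w|^2+\int\frac{|Az-w|^2}{r^2}\,dr\le C(D^2+\varepsilon^2Z^2)\le C\varepsilon Y^2.\tag{6.5}$$
Integrate (6.2) over $[r_0,R]$. We have $\mathcal H(r_0)\le0$, because $v<0$ at $r_0$. Using (4.4) and (6.5), and absorbing $C\varepsilon Y^2$, we get
$$Y^2+|\mathcal H(R)|\le C(|w|^2+\Sigma).\tag{6.6}$$
It remains to estimate the three terms on the right of (4.5).

*The sonic condition.* On $[r_*,r_*+\varepsilon^{1/2}]$ we have $|A\ell|\le C\varepsilon^{1/2}$. Square the identity $\ell\cdot w=(A\ell)\cdot z-\ell\cdot(Az-w)$ and average over this interval. By (6.5),
$$(\ell\cdot w)^2\le C\varepsilon^{1/2}Y^2.\tag{6.7}$$

*The pressure condition.* At $r=R$ we have $z^\flat\cdot w=y_1(R)$ and $z^\flat=z_\infty+O(1/R)$. Therefore
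$$(z_\infty\cdot w)^2\le C\Sigma+CR^{-2}|w|^2.\tag{6.8}$$

*The entropy condition.* On $[2r_*,\infty)$ the matrix $A^{-1}$ is bounded. By (6.5) and the definition of $Y$, there is $r_1\in[2r_*,3r_*]$ at which
$$|f^\perp|_\mu+|z-A^{-1}w|\le C\varepsilon^{1/2}Y .$$
Write $\mathrm{Err}$ for any quantity bounded by $C\varepsilon^{1/2}(Y^2+|w|^2)$. Then
$$\mathcal H(r_1)=w\cdot A(r_1)^{-1}w+\mathrm{Err}.$$
Since $A'=O(r^{-2})$ and $(A^{-1})'=-A^{-1}A'A^{-1}$, estimate (6.5) also gives
$$\int_{r_1}^Rz\cdot A'z\,dr=w\cdot A(r_1)^{-1}w-w\cdot A(R)^{-1}w+\mathrm{Err}.$$
Integrate (6.2) over $[r_1,R]$. The terms at $r_1$ cancel, leaving
$$\mathcal H(R)-w\cdot A(R)^{-1}w\le CG^2/\varepsilon+\mathrm{Err}.$$
Consequently,
$$-w\cdot A_\infty^{-1}w\le C\Sigma+C(\varepsilon^{1/2}+R^{-1})(Y^2+|w|^2).\tag{6.9}$$

Substituting (6.7)–(6.9) into (4.5) gives
$$|w|^2\le C\Sigma+C(\varepsilon^{1/2}+R^{-1})(Y^2+|w|^2).$$
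Together with (6.6) and (6.5), this proves the proposition. ∎

## 7. Estimates at infinity

The norm $Z$ gives no decay of the density and temperature perturbations. We obtain decay from two further moment equations, which serve as a finite-rank compensator.

### 7.1. The moment equations

By (1.5), $\mathbb P\big(p_1(E-h)J\big)=0$. Let $\chi_1=p_1$, and let $\chi_2$ be the tame solution of
$$L(J\chi_2)=p_1(E-h)J$$
given by Lemma 3.4. Define
$$y_i=\langle v\chi_if\rangle\quad(i=1,2),\qquad\mathfrak q=\langle p_1(E-h)f\rangle .$$

**Lemma 7.1.** *There is $r_2$, independent of $\varepsilon$ and $R$, such that for $r\ge r_2$*
$$|f|_\mu\le C\big(|y|+|f^\perp|_\mu+r^{-2}|\Phi|\big),\qquad|z|\le C\big(|y|+|f^\perp|_\mu+|\Phi|\big).\tag{7.1}$$
*For all $r$,*
$$|y'|\le C\big(r^{-2}|z|+r^{-1}|f^\perp|_\mu\big)+\frac C\varepsilon\big(|\mathfrak q|+|g/E|_\mu\big),\tag{7.2}$$
$$|\mathfrak q|\le C|f^\perp|_\mu,\qquad|\mathfrak q|\le Cr^{-2}\big(|\Phi|+|z|+|f^\perp|_\mu\big).\tag{7.3}$$

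*Proof.* Write $\mathbb Pf=J\big(x_1+x_2(E-h)+x_3s^2p_1\big)$, so that $|x|$ and $|z|$ are comparable. Since $v$ is a collision invariant, $\Phi_1=r^2\langle v\,\mathbb Pf\rangle$. This gives
$$|x_3|\le C\big(|\Phi_1|+|x_1|+|x_2|\big).\tag{7.4}$$
Next,
$$y=W\begin{pmatrix}\langle p_1^2J\rangle&0\\ \langle p_1\chi_2J\rangle&\langle\chi_2L(J\chi_2)\rangle\end{pmatrix}\binom{x_1}{x_2}+O\big(r^{-2}|x|+|f^\perp|_\mu\big).$$
By (3.1), the matrix is uniformly invertible. With (7.4), this gives (7.1) for large $r$.

By (1.4),
$$y_i'=\big\langle f\,(X\chi_i-2v\chi_i/r)\big\rangle+\varepsilon^{-1}\big\langle\chi_i(Lf+\mathcal Bf+g)\big\rangle .$$
By symmetry of $L$, $\langle\chi_1Lf\rangle=0$ and $\langle\chi_2Lf\rangle=\mathfrak q$. In the first bracket, $f^\perp$ contributes $O(r^{-1}|f^\perp|_\mu)$. For the fluid part, the terms of order $1/r$ cancel. Indeed, by (1.4) again,
$$\big\langle\psi J\,(X\chi_i-2v\chi_i/r)\big\rangle=\langle v\chi_i\psi J\rangle'-\langle\chi_iX(\psi J)\rangle=O(r^{-2}).$$
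With (5.2), this proves (7.2).

The first bound in (7.3) holds because $\mathbb Pf$ does not contribute to $\mathfrak q$. For the second, write
$$W\mathfrak q=\langle v(E-h)f\rangle+u\langle E(E-h)f\rangle,$$
and note that $E-h$ is a bounded linear combination of $1$ and $\log J$. ∎

### 7.2. The pointwise estimate on a bounded interval

**Proposition 7.2.** *If $R<\infty$ is large and $f$ satisfies (5.8), then (5.4) holds, uniformly in $R$.*

*Proof.* Normalize $\|g/E\|_2\le1$, so that $G\le C$. By (5.8), $\mathcal H(R)\ge0$. By the Cauchy–Schwarz inequality, $|y(R)|^2\le CR^{-2}\mathcal H(R)$. For large $R$, Proposition 6.2 therefore gives
$$Z+\sup|\Phi|+R\,|y(R)|\le C\varepsilon^{-1/2},\qquad D\le C.\tag{7.5}$$

By (7.2) and the second bound in (7.3),
$$|y'|\le\frac C\varepsilon\Big(\frac{|z|+\varepsilon^{-1/2}}{r^2}+\frac{|f^\perp|_\mu}{r}\Big).$$
Integrate from $r$ to $R$, using $\int_r^R\tilde r^{-1}|f^\perp|_\mu\,d\tilde r\le r^{-3/2}D$ and (7.5). This gives $\sup|y|\le C\varepsilon^{-3/2}$.

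By (7.1), it follows that $|z|\le C(\varepsilon^{-3/2}+|f^\perp|_\mu)$ for $r\ge r_2$. Integrating again with this bound gives $|y|\le C\varepsilon^{-5/2}/r$ there. Hence, on all of $[r_0,R]$,
$$r|f|_\mu\le C\varepsilon^{-5/2}+\phi(r),\qquad\|\phi\|_{L^2}\le C(Z+D)\le C\varepsilon^{-1/2}.\tag{7.6}$$

Now $f=\mathcal T\big((K_s+\mathcal B)f+K_cf+g\big)$. By (5.9) and (5.10),
$$\|f\|_1\le C\big(\|K_cf\|_1+1\big).$$
By (5.11) and the equation, $\|\partial_rK_cf\|_1\le C\varepsilon^{-1}(\|f\|_1+1)$. Also $|K_cf|_\infty\le C|f|_\mu$. Compare $K_cf(r)$ with its mean over an adjacent interval of length $\tau\varepsilon$, and use (7.6):
$$\|K_cf\|_1\le C\varepsilon^{-5/2}+C(\tau\varepsilon)^{-1/2}\varepsilon^{-1/2}+C\tau\big(\|f\|_1+1\big).$$
Choosing $\tau$ small, independently of $\varepsilon$ and $R$, completes the proof. ∎

### 7.3. The estimate on the half-line

**Proposition 7.3.** *If $R=\infty$, then (5.5) holds.*

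*Proof.* Since $\|f\|_1<\infty$, the function $\mathcal H$ is bounded and $x_1,x_2=O(1/r)$. The flux $\Phi_1$ is constant, so (7.4) shows that $z$ is bounded. Thus $Z<\infty$, and integrating (6.2) gives $D<\infty$.

Choose $R_j\to\infty$ with $R_j|f^\perp(R_j)|_\mu\to0$. Because $\mu$ is even in $p_1$,
$$r^2\langle v(\mathbb Pf)^2/\mu\rangle=O\big(|x_3|(|x_1|+|x_2|)+|\mathbb Pf|_\mu^2\big)=O(1/r).$$
Hence $\mathcal H(R_j)\to0$. Also $y(r)\to0$ as $r\to\infty$. Applying Proposition 6.2 on $[r_0,R_j]$ and letting $j\to\infty$, we obtain
$$Z+\sup|\Phi|\le C\varepsilon^{-1/2}G,\qquad D\le CG .$$
Hardy's inequality, (7.2) and the first bound in (7.3) now give
$$\|y\|_{L^2}\le2\|ry'\|_{L^2}\le C\varepsilon^{-1}G .$$
To conclude, use (7.1) for $r\ge r_2$, and the bounds on $Z$ and $D$ for $r\le r_2$. ∎

## 8. Existence for the linearized problem

*Proof of Proposition 5.1.* Uniqueness and (5.5) follow from Proposition 7.3. It remains to construct a solution satisfying (5.4).

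Let $R<\infty$ be large. Let $\mathcal X$ be the Banach space of symmetric functions $\phi$ on $[r_0,R]\times\mathbb R^3$ with $\|\phi/E\|_1<\infty$. By (5.9) and (5.10), the operator
$$\mathcal S=\big(I-\mathcal T(K_s+\mathcal B)\big)^{-1}\mathcal T$$
is well defined on $\mathcal X$. The function $f=\mathcal S\phi$ satisfies (5.8) and
$$\mathcal Lf=\phi-K_c\mathcal S\phi .$$

By (5.11), $K_c\mathcal S$ maps bounded subsets of $\mathcal X$ to uniformly bounded, uniformly Lipschitz functions with a fixed compact support. It is therefore compact on $\mathcal X$.

Suppose $\phi=K_c\mathcal S\phi$. Then $f=\mathcal S\phi$ solves $\mathcal Lf=0$ with (5.8). By Proposition 7.2, $f=0$, and so $\phi=K_cf=0$. By the Fredholm alternative, $I-K_c\mathcal S$ is invertible.

Thus $\mathcal Lf_R=g$ has a solution on $[r_0,R]$ satisfying (5.8). By Proposition 7.2, it obeys (5.4) uniformly in $R$. Extend $f_R$ by zero, and extract a weak-$*$ limit of $rf_R/\rho$ as $R\to\infty$. By (2.1) and (2.2), the adjoint of $L+\mathcal B$ maps test functions to functions that are $O(E)$. The equation therefore passes to the limit in the sense of distributions, and the limit satisfies (5.4). ∎

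This completes the proof of Theorem 1.1.
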